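\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
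\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frq}{{\mathfrak q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\title{Eisenstein series and the non-abelian Leopoldt conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-abelian Leopoldt conjecture predicts the dimensions of $p$-adic families of Galois representations. We prove its cohomological form, over every CM field and unconditionally, for almost all modular forms of level one when $p = 3, 5, 7$: the number of exceptions in each weight is bounded. For every odd prime we prove it for a positive proportion of these forms. The same holds for their principal lifts to any adjoint group whose Weyl group contains $-1$. We also prove that the adjoint $p$-adic regulator over any CM field is injective along Coleman families through critical Eisenstein series, so that the trianguline tangent space has the dimension predicted by Hida and Urban. The defect in these results is unbounded, and the classical Leopoldt conjecture is not assumed. When it does hold for a number field, we obtain the first two results over that field for every adjoint group. This is a partial converse to a theorem of Khare and Thorne.
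\end{abstract}

\tableofcontents

\section{Introduction}

Fix an odd prime $p$. For a number field $K$, write $G_{K,S}$ for its Galois group with ramification restricted to a finite set of primes $S \ni p$. Leopoldt's conjecture for $(K,p)$ amounts to the vanishing of $H^2(G_{K,S}, \Q_p)$.

Mazur \cite{Maz89} observed that this is the one-dimensional case of a question about deformation rings. Let $G$ be an adjoint semisimple group over $\Qbar_p$ with Lie algebra $\frg$, and let $\rho : G_{K,S} \to G(\Qbar_p)$ be a continuous homomorphism with $H^0(G_{K,S}, \frg) = 0$. The deformation ring of $\rho$ can be presented with $h^1$ generators and $h^2$ relations, where $h^i = \dim H^i(G_{K,S}, \frg)$. One expects its dimension to be $h^1 - h^2$. At motivic points Jannsen \cite{Jan89} predicts more.

\begin{conjecture}\label{conj_nal}
If $\frg$ is the realization of a pure motive, then $H^2(G_{K,S}, \frg) = 0$.
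\end{conjecture}

There are parallel conjectures for ordinary families \cite{Hid98} and for families of finite slope \cite{Urb11, Han17}. Following Hida, statements of this kind are called non-abelian Leopoldt conjectures; see \cite{BGKK, BGW} for recent discussions.

Their difficulty is measured by the defect $l_0$. When $l_0 = 0$, Conjecture \ref{conj_nal} follows from the vanishing of the Bloch--Kato group $H^1_f(K, \frg)$, which is accessible by patching \cite{Kis04, All16, NT23}. Over a CM field $F$ of degree $2d$, on the other hand, we have
\[ l_0 = d \cdot \rank G. \]
The group $H^1_f(F, \frg)$ can still be treated by patching \cite{AHTW}. Its vanishing leaves a space $H^1_f(F, \frg(1))$ of dimension $l_0$, which plays the role of the unit group, and one has to show that this space injects into local cohomology. The conjectures on dimensions of automorphic families can be handled at cuspidal points when $l_0 = 1$, by the vanishing of cohomology in impure weights \cite{Han17, KT17}. That argument gives nothing further when $l_0 > 1$. Moreover, Khare and Thorne \cite{KT17} showed, granting local-global compatibility, that Hida's conjecture for $\GL_n$ over CM fields implies Leopoldt's conjecture for large classes of totally real fields. One might therefore expect any result valid over all CM fields to depend on Leopoldt's conjecture. We show that this is not so.

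By an \emph{eigenform} we mean a normalized cuspidal Hecke eigenform for $\SL_2(\Z)$ with coefficients in $\Qbar_p$. There are $k/12 + O(1)$ eigenforms of each even weight $k$. Composing the Galois representation $\rho_f$ with the principal homomorphism $\PGL_2 \to G$ gives a $G$-valued representation. We write $\frg_f$ for $\frg$ with the resulting Galois action. For example, if $G = \PGL_2$ then $\frg_f = \ad^0 \rho_f$. We call $f$ \emph{unobstructed over $K$} if $H^2(G_{K,S}, \frg_f) = 0$, and \emph{obstructed} otherwise. Our main result is as follows.

\begin{theorem}\label{thm_cm}
Let $F$ be any CM field, and suppose that the Weyl group of $G$ contains $-1$.
\begin{enumerate}
\item If $p \in \{3,5,7\}$, then the number of eigenforms of weight $k$ which are obstructed over $F$ is bounded independently of $k$.
\item If $p$ is regular, then the same is true among eigenforms with reducible residual representation.
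\item For any odd $p$, there is $c > 0$ such that for every sufficiently large even $k$, at least $ck$ eigenforms of weight $k$ are unobstructed over $F$.
\end{enumerate}
\end{theorem}

The theorem covers the types $A_1$, $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ and $G_2$. At each unobstructed form the deformation ring over $F$ is a power series ring in $d \dim G$ variables, which is the dimension expected by Mazur. In contrast with constructions of smooth deformation rings by Ramakrishna's method \cite{Ram02}, no auxiliary primes enter the level, and there is no condition on $F$ or on the behaviour of $p$ in $F$.

For the remaining groups, including $\PGL_n$, and for arbitrary number fields, we have an implication in the direction opposite to that of \cite{KT17}.

\begin{theorem}\label{thm_converse}
Let $K$ be a number field for which Leopoldt's conjecture holds at $p$. Then the three conclusions of Theorem \ref{thm_cm} hold over $K$, for every $G$.
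\end{theorem}

The conjectures of Hida and Urban correspond to a finer statement than Conjecture \ref{conj_nal}, namely the injectivity of a $p$-adic regulator (cf.\ \cite{HT17}). Let $(f, \alpha)$ be a refined eigenform, so that $\alpha$ is a root of the Hecke polynomial of $f$ at $p$, and let $E$ be a field of coefficients. When $\alpha$ has small slope, we recall in \S \ref{sec_regulator} the definition of the trianguline tangent space $H^1_\alpha(F, \ad^0 \rho_f)$ and of a map
\[ \reg_\alpha : H^1_f(F, \ad^0 \rho_f(1)) \to (\cO_F \otimes \Z_p)^\times \,\widehat{\otimes}\, E. \]

\begin{theorem}\label{thm_regulator}
Let $F$ be any CM field, of degree $2d$. For all but finitely many even $k \geq 4$, the critical Eisenstein series of weight $k$ has a neighbourhood in the eigencurve in which all but finitely many of the infinitely many refined eigenforms $(f,\alpha)$ have the following properties.
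\begin{enumerate}
\item The space $H^1_f(F, \ad^0 \rho_f(1))$ has dimension $d$, and $\reg_\alpha$ is injective.
\item The space $H^1_\alpha(F, \ad^0 \rho_f)$ has dimension $d = [F:\Q] - l_0$.
\end{enumerate}
\end{theorem}

These theorems fall short of the full conjectures. We prove nothing new about Leopoldt's conjecture itself, or about the ordinary, residually irreducible case considered in \cite{KT17}. Our statements also concern Galois representations. To pass from Theorem \ref{thm_regulator} to the eigenvariety of $\GL_2$ over $F$, one would need a form of the local-global compatibility of \cite{McD} that allows reducible residual representations.

The idea of the proof is to divide the problem between two different points of one family. Let $F^+$ be the maximal totally real subfield of $F$, and let $\delta$ be the quadratic character of $F/F^+$. Then
\[ H^2(G_{F,S}, \frg_f) = H^2(G_{F^+,S}, \frg_f) \oplus H^2(G_{F^+,S}, \frg_f \otimes \delta). \]
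The first summand belongs to a problem of defect zero, and vanishes at every cusp form by a theorem of Newton and Thorne. The whole defect lies in the second summand. To treat it, we let $f$ degenerate to an Eisenstein series, where $\frg_f$ becomes an iterated extension of Tate twists. The non-trivial twists are dealt with by Iwasawa theory. The trivial twist contributes the Leopoldt defect of $F^+$ to the first summand, but to the second it contributes only $H^2(G_{F^+,S}, \delta)$, and this is zero. Thus the second summand vanishes at the Eisenstein point, and hence generically, while the first never has to be evaluated there.

Deforming critical Eisenstein series in order to study Selmer groups is an idea of Skinner--Urban \cite{SU06} and Bella\"iche--Chenevier \cite{BC06, BC09}. They use the cusp forms to learn about the Eisenstein point, whereas we transfer information the other way.

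It then remains to turn a generic statement into a count. We show that a curve in the spectrum of the big Hecke algebra contains a bounded number of eigenforms of each weight. This combines Fu's bound for multiplicities in Iwasawa modules \cite{Fu24} with the bound for Gelfand--Kirillov dimension due to Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS23}. Related estimates, of square-root size, come from mod $p$ Hecke algebras; see \cite{NS12, Tru, Xue}.

The paper is arranged as follows. Section \ref{sec_iwasawa} contains two lemmas on Iwasawa algebras. Section \ref{sec_galois} gives the vanishing results for Tate twists and over totally real fields. In Section \ref{sec_eisenstein} we study the family through a critical Eisenstein series, together with its triangulation. In Section \ref{sec_completed} we count eigenforms in Zariski closed sets. The three theorems are proved in Section \ref{sec_proofs}.

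\subsection{Notation}

Given a number field $K$, we fix a finite set $S$ of rational primes containing $p$ and the primes ramified in $K$. The group $G_{K,S}$ is the Galois group of the maximal extension of $K$ unramified outside $S$ and $\infty$. As $p$ is odd, it has $p$-cohomological dimension at most $2$. We abbreviate $H^i(K, M) = H^i(G_{K,S}, M)$, and write $h^i$ for dimensions. CM fields are assumed to be imaginary, and for a CM field $F$ we use the same set $S$ for $F$ and $F^+$.

We write $\epsilon$ for the cyclotomic character, which has Hodge--Tate weight $-1$, and $\omega$ for its reduction. We write $c$ for a complex conjugation. Frobenius elements are geometric.

If $f$ is an eigenform of weight $k$, then $\tr \rho_f(\Frob_l) = a_l(f)$ and $\det \rho_f = \epsilon^{1-k}$. The representation $\rho_f$ is unramified outside $p$, and crystalline at $p$ with weights $\{0, k-1\}$. Since $f$ does not have complex multiplication, the Zariski closure of the image of any open subgroup contains $\SL_2$. We put $r_f = \rho_f \otimes \epsilon^{k/2-1}$, which has determinant $\epsilon^{-1}$.

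For a representation $V$ of rank 2, we put
\[ W_j(V) = \Sym^{2j} V \otimes (\det V)^{-j}. \]
This is self-dual and is unchanged by twisting $V$, and $W_1(V) = \ad^0 V$. We write $W_j(f) = W_j(\rho_f)$. By Deligne's theorem, the eigenvalues of Frobenius on $W_j(f)$ have complex absolute value $1$ at every prime (at $p$, we mean the crystalline Frobenius). We refer to this fact as \emph{purity}.

\section{Preliminaries on Iwasawa algebras}\label{sec_iwasawa}

Let $U = \PGL_2(\Z_p)$, and let $U_1$ be its first congruence subgroup, which we identify with that of $\SL_2(\Z_p)$. Put $\Lambda = \Z_p \llbracket U_1 \rrbracket [1/p]$ and $\Lambda_U = \Z_p \llbracket U \rrbracket[1/p]$.

The ring $\Lambda$ is an Auslander regular Noetherian domain. A finitely generated module $N$ is \emph{pseudo-null} if $\Ext^i_\Lambda(N, \Lambda) = 0$ for $i = 0, 1$. Equivalently, the dual Banach representation has Gelfand--Kirillov dimension at most $1$. Pseudo-null modules are torsion, and are closed under subquotients and extensions; see \cite[\S 3]{DPS23}.

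\begin{lemma}\label{lem_bijective}
Let $N$ be a finitely generated torsion-free $\Lambda$-module, and let $\tau \in \End_\Lambda(N)$. If $N/\tau N$ is pseudo-null, then it is zero.
\end{lemma}
\begin{proof}
The cokernel of $\tau$ has rank $0$. So does the kernel, and therefore $\tau$ is injective. Write $N^\ast = \Hom_\Lambda(N, \Lambda)$. The long exact sequence of $\Ext$ groups shows that $\tau$ is bijective on $N^\ast$, hence on $N^{\ast\ast}$. Since $N$ is torsion-free, it embeds in $N^{\ast\ast}$. On the Noetherian module $N^{\ast\ast}/N$, the map $\tau$ is surjective, hence bijective. It follows that $\tau$ is bijective on $N$.
\end{proof}

For even $k \geq 4$, let $L_k = \Sym^{k-2} \Q_p^2 \otimes \det^{1-k/2}$. This is a self-dual representation of $U$. We use the following case of \cite[Theorem 1.4]{Fu24}.

\begin{theorem}[Fu]\label{thm_fu}
If $N$ is a finitely generated torsion $\Lambda$-module, then $\dim_{\Q_p} \Hom_\Lambda(N, L_k)$ is bounded independently of $k$.
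\end{theorem}

\begin{lemma}\label{lem_rank}
Let $u \in \Lambda_U$ be non-zero. Then there are constants $r, C > 0$ such that $\dim u L_k \geq (k - C)/r$ for all $k$.
\end{lemma}
\begin{proof}
The group $U$ has no non-trivial finite normal subgroup, so $\F_p \llbracket U \rrbracket$ is a prime ring \cite[Theorem A]{AB07}. Scaling by powers of $p$ and reducing modulo $p$, we see that $\Lambda_U$ is prime too. By Goldie's theorem, the two-sided ideal generated by $u$ contains a non-zero-divisor $w = \sum_{i=1}^r a_i u b_i$.

The module $\Lambda_U/\Lambda_U w$ has $\Lambda$-rank $0$. The kernel of $w$ on $L_k$ is $\Hom_{\Lambda_U}(\Lambda_U/\Lambda_U w, L_k)$, so has bounded dimension by Theorem \ref{thm_fu}. The lemma follows, as $\dim w L_k \leq r \dim u L_k$.
\end{proof}

\section{Galois cohomology}\label{sec_galois}

\subsection{Tate twists}

The first lemma is a well-known form of Iwasawa's weak Leopoldt theorem (cf.\ \cite{Sch79}).

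\begin{lemma}\label{lem_twists}
For any number field $K$, we have $H^2(K, \Q_p(n)) = 0$ for all but finitely many $n \in \Z$.
\end{lemma}
\begin{proof}
We may assume that $\zeta_p \in K$. Let $K_\infty = K(\zeta_{p^\infty})$ and $\Gamma_K = \Gal(K_\infty/K)$. Let $\mathfrak{X}$ be the maximal abelian pro-$p$ quotient of $G_{K_\infty, S}$, which is a finitely generated $\Z_p \llbracket \Gamma_K \rrbracket$-module. We have $H^2(G_{K_\infty,S}, \Q_p/\Z_p) = 0$ by \cite[Theorem 10.3.25]{NSW08}. By Hochschild--Serre, $H^2(K, \Q_p/\Z_p(n))$ is therefore dual to $\mathfrak{X}(-n)^{\Gamma_K}$. This group is finite unless $\epsilon^n$ is a zero of the characteristic series of the torsion submodule of $\mathfrak{X}$.
\end{proof}

\begin{lemma}\label{lem_delta}
Let $F$ be a CM field. Then $H^2(F^+, \delta(n)) = 0$ for $n = 0$, and for all but finitely many $n \in \Z$.
\end{lemma}
\begin{proof}
The second assertion follows from Lemma \ref{lem_twists} for $F$. The group $H^1(F^+, \delta)$ is the $-1$ eigenspace for $c$ in $\Hom(G_{F,S}, \Q_p)$. By class field theory it embeds in the $-1$ eigenspace of $\Hom((\cO_F \otimes \Z_p)^\times, \Q_p)$, which has dimension $d = [F^+ : \Q]$. The Euler characteristic formula gives $h^1(F^+, \delta) - h^2(F^+, \delta) = d$, so $h^2(F^+, \delta) = 0$.
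\end{proof}

\subsection{Totally real fields}

\begin{proposition}\label{prop_real}
Let $F^+$ be a totally real field, let $f$ be an eigenform, and let $j$ be odd. Then, with $W = W_j(f)$, we have
\[ H^1_f(F^+, W) = H^1_f(F^+, W(1)) = H^2(F^+, W) = 0. \]
\end{proposition}
\begin{proof}
The representation $r = \Sym^j r_f$ is symplectic with multiplier $\epsilon^{-j}$, and belongs to a regular, irreducible compatible system. By \cite[Theorem A]{BLGGT} it becomes automorphic over a finite totally real extension $L^+/F^+$. After base change to a suitable quadratic CM extension $L/L^+$, it is associated to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_{j+1}(\mathbb{A}_L)$.

We now apply \cite[Theorem A]{NT23}. For such a representation, this says that $H^1_f(L^+, \ad r) = 0$ provided that $r(G_{L(\zeta_{p^\infty})})$ is enormous. Here $c$ acts on $\ad r$ by minus the adjoint for the conjugate self-duality. The Zariski closure of $r(G_{L(\zeta_{p^\infty})})$ is $\Sym^j \SL_2$. This group is connected, acts irreducibly, and contains a regular semisimple element, so the image is enormous (see the examples in \cite[\S 2]{NT23}).

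The conjugate self-duality is given by $(v, w) \mapsto \langle v, r(c) w \rangle$, where $\langle \cdot, \cdot \rangle$ is the symplectic form. On the direct summand $\mathfrak{sp}_{j+1} \subset \ad r$, the action of $G_{L^+}$ is therefore the usual adjoint action. Since $\mathfrak{sp}_{j+1} = W_1 \oplus W_3 \oplus \dots \oplus W_j$, we get $H^1_f(L^+, W) = 0$. Restriction is injective, so $H^1_f(F^+, W) = 0$.

Exactly $j$ of the Hodge--Tate weights of $W$ are negative. The eigenvalues of $c$ on $W$ are $(-1)^i$ for $-j \leq i \leq j$, and exactly $j$ of these equal $1$, because $j$ is odd. The Greenberg--Wiles formula thus gives $h^1_f(F^+, W(1)) = h^1_f(F^+, W) = 0$.

In particular, no non-zero class in $H^1(F^+, W(1))$ is trivial at all places above $S$. By Poitou--Tate duality, $H^2(F^+, W)$ embeds in $\oplus_{v | S} H^0(F^+_v, W(1))^\vee$, which is zero by purity.
\end{proof}

\subsection{Pseudocharacters}\label{sec_pseudo}

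We recall Wiles's construction \cite[\S 2.2]{Wil88}. Let $A$ be a domain in which $2$ is invertible. Let $T : G_{\Q, \{p\}} \to A$ be a two-dimensional pseudocharacter with $T(c) = 0$, which is absolutely irreducible at some prime of $A$. Then $T$ is the trace of a representation
\[ g \mapsto \begin{pmatrix} \mathsf a(g) & \mathsf b(g) \\ \mathsf c(g) & \mathsf d(g) \end{pmatrix} \in \GL_2(\Frac A), \qquad c \mapsto \diag(1,-1). \]
The functions $\mathsf a(g), \mathsf d(g) = (T(g) \pm T(gc))/2$ and $\mathsf b(g) \mathsf c(h) = \mathsf a(gh) - \mathsf a(g) \mathsf a(h)$ take values in $A$, and are continuous if $T$ is. The pseudocharacter is absolutely irreducible at a prime $\frp$ if and only if some $\mathsf b(g) \mathsf c(h)$ lies outside $\frp$.

\section{Critical Eisenstein series}\label{sec_eisenstein}

\subsection{The family}

Let $k \geq 4$ be even, and put $m = k-1$. The eigencurve of tame level $1$ \cite{CM98} carries a pseudocharacter and a function $\alpha$, the eigenvalue of the Hecke operator at $p$. It has a $\Q_p$-point $x_k$ attached to $E_k(q) - E_k(q^p)$. At this point the pseudocharacter is $1 + \epsilon^{-m}$, and $\alpha = p^m$.

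\begin{lemma}\label{lem_family}
There are a smooth connected affinoid neighbourhood $X = \operatorname{Sp} A$ of $x_k$, and a continuous representation $V$ of $G_{\Q, \{p\}}$ on a free $A$-module of rank $2$, with the following properties.
\begin{enumerate}
\item There is a non-split exact sequence $0 \to \Q_p \to V_{x_k} \to \Q_p(-m) \to 0$.
\item Let $Z \subset X(\Qbar_p)$ be the set of points of integer weight greater than $2k$. Each $z \in Z$ is a refined eigenform $(f, \alpha)$ with $v_p(\alpha) = m$, and $V_z \cong \rho_f$.
\item Infinitely many points of $Z$ have weight congruent to $k$ modulo $2(p-1)$. At these points $\overline{r}_f^{\mathrm{ss}} = \omega^{k/2-1} \oplus \omega^{-k/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The eigencurve is smooth at $x_k$ by \cite{BC06}. Choose $X$ smooth and connected, with $v_p(\alpha) = m$ on $X$. A point of weight $k' > 2k$ is classical, by Coleman's theorem \cite{Col96}. Its slope is different from $0$, $k'-1$ and $(k'-2)/2$, so it is cuspidal and old at $p$. The image of $X$ in weight space contains a disc around $k$, and the residual pseudocharacter is constant on $X$. This gives the third assertion.

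Now apply \S \ref{sec_pseudo}. The entries $\mathsf b(g)$ generate a non-zero fractional ideal of the Dedekind domain $A$. After shrinking $X$ and conjugating by a diagonal matrix, we may assume that this ideal is $A$. All entries then lie in $A$. They are continuous, since multiplication by a non-zero element of $A$ is a closed embedding. This defines $V$.

The entries $\mathsf c(g)$ vanish at $x_k$, where the pseudocharacter is reducible. So $V_{x_k}$ is upper triangular, with the even character as its subrepresentation. If it were split, then the $-1$ eigenline of $c$ would be Galois stable, and every $\mathsf b(g)$ would vanish at $x_k$. This is not the case.
\end{proof}

By \cite[\S 1]{Pot13}, the cohomology of $G_{K,S}$ with coefficients in a finite free $A$-module is computed by a perfect complex, compatibly with specialization. Hence a cohomology group which vanishes at one point of $X$ vanishes at all but finitely many points.

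\begin{proposition}\label{prop_one_form}
Let $K$ be a number field, and let $\chi : G_{K,S} \to \{ \pm 1 \}$ be a character such that $H^2(K, \chi) = 0$. Fix $J \geq 1$ and $a \in \Z$. Then there is an eigenform $f$ with $\overline{r}_f^{\mathrm{ss}} = \omega^{a-1} \oplus \omega^{-a}$, such that $H^2(K, W_j(f) \otimes \chi) = 0$ for $1 \leq j \leq J$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem_twists} to the field cut out by $\chi$. We can then choose $k \equiv 2a \bmod 2(p-1)$ so large that $H^2(K, \chi(im)) = 0$ for $0 < |i| \leq J$. The representation $W_j(V_{x_k}) \otimes \chi$ has a filtration with graded pieces $\chi(im)$, $-j \leq i \leq j$, so its $H^2$ vanishes. The same therefore holds at all but finitely many points of $X$, and we conclude by Lemma \ref{lem_family}.
\end{proof}

\subsection{The triangulation}

This subsection is needed only for Theorem \ref{thm_regulator}. We write $\cR$ for the Robba ring, $t \in \cR$ for Fontaine's element, and $D(M)$ for the $(\varphi, \Gamma)$-module of $M|_{G_{\Q_p}}$. If $D$ is a $(\varphi,\Gamma)$-module and $L/\Q_p$ is finite, then $H^i(L, D)$ denotes the cohomology of its restriction to $L$.

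We use the following facts from \cite{KPX14}. In families, this cohomology is computed by a perfect complex in degrees $[0,2]$, compatibly with specialization. It agrees with Galois cohomology when $D = D(M)$. It satisfies Tate duality and the local Euler characteristic formula.

Let $\cR_A(\alpha)$ be the rank one module with a basis on which $\Gamma$ acts trivially and $\varphi$ acts by $\alpha$. At each of the infinitely many points $z \in Z$, there is a non-zero morphism $\cR(\alpha(z)) \to D(V_z)$. The $A$-module $\Hom_{\varphi, \Gamma}(\cR_A(\alpha), D(V))$ is therefore non-zero. It is the kernel of a map of finite projective modules over a Dedekind domain, hence a direct summand of the source. So we can choose a morphism
\[ s : \cR_A(\alpha) \to D(V) \]
which is non-zero at $x_k$, and thus at all but finitely many points. We also write $s$ for the image of the basis vector. Put $W = \ad^0 V$, and define
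\begin{equation}\label{eqn_q}
q : D(W) \to Q = \cR_A(\alpha^{-2}) \otimes \det D(V), \qquad q(Y) = s \wedge Y s.
\end{equation}

Let $z \in Z$ have weight $k'$, and suppose that $s_z \neq 0$. The refinement is non-critical, since $m < k'-1$. Hence $s_z$ generates a saturated submodule $D_\alpha \subset D(V_z)$, and $q_z$ is the natural surjection
\[ D(W_z) \to \Hom(D_\alpha, D(V_z)/D_\alpha) = Q_z. \]

\begin{proposition}\label{prop_injective}
Let $F$ be a CM field. For all but finitely many $k$, the map
\begin{equation}\label{eqn_minus}
q_x : H^1(F^+, W_x \otimes \delta) \to \bigoplus_{v | p} H^1(F^+_v, Q_x \otimes \delta)
\end{equation}
is injective for all but finitely many $x \in X$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem_twists} and \ref{lem_delta}, we may assume that
\begin{equation}\label{eqn_assume}
H^2(F^+, \delta(\pm m)) = 0, \qquad H^2(G_{\Q, \{p\}}, \Q_p(1-m)) = 0.
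\end{equation}
Let $C$ be the mapping fibre of
\[ R\Gamma(G_{F^+,S}, W \otimes \delta) \to \bigoplus_{v|p} R\Gamma(F^+_v, Q \otimes \delta). \]
It is a perfect complex of $A$-modules, and $H^1$ of its specialization at $x$ surjects onto the kernel of (\ref{eqn_minus}). At $x = x_k$ this surjection is an isomorphism. Indeed, $Q_{x_k}$ is crystalline with Frobenius eigenvalue $p^{-m}$, so has no invariants over any finite extension of $\Q_p$. It therefore suffices to prove injectivity at $x_k$. We specialize everything to this point and drop it from the notation.

We first check that $s$ generates a saturated submodule of $D(V)$. By (\ref{eqn_assume}) and Poitou--Tate duality, $H^1(G_{\Q,\{p\}}, \Q_p(m))$ injects into $H^1(\Q_p, \Q_p(m))$. Hence the sequence
\[ 0 \to \cR \to D(V) \to \cR(-m) \to 0 \]
does not split. Choose a basis $e_1, e_2$ of $D(V)$, where $e_1$ is the standard basis of $\cR$ and $e_2$ lifts the standard basis of $\cR(-m)$.

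The vector $s$ is fixed by $\Gamma$, and $\varphi(s) = p^m s$. Since $\cR^\Gamma = \Q_p$, it does not lie in $\cR e_1$. After rescaling, we therefore have $s = u e_1 + t^m e_2$ for some $u \in \cR$. The saturation of $\cR s$ is $t^{-b} \cR s$ for some $0 \leq b \leq m$. It has Hodge--Tate weight $b$, so $b \in \{0, m\}$. If $b = m$ then the sequence splits. So $b = 0$, which means that $u$ is a unit modulo $t$.

Let $\frn \subset \frb \subset W$ be the strictly upper triangular and the upper triangular matrices. Then $\frn = \Q_p(m)$, $\frb/\frn = \Q_p$, and $W/\frb = \Q_p(-m)$. From (\ref{eqn_q}) we calculate
\[ q \begin{pmatrix} y_1 & y_2 \\ 0 & -y_1 \end{pmatrix} = - t^m (2 u y_1 + t^m y_2)\, e_1 \wedge e_2. \]
It follows that $q(D(\frb)) \subset t^m Q$. Moreover, the composite $D(\frb) \to t^m Q/t^{m+1} Q$ factors as
\begin{equation}\label{eqn_factor}
D(\frb) \to D(\frb/\frn) = \cR \to \cR/t \xrightarrow{\ \sim\ } t^m Q/t^{m+1} Q.
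\end{equation}
The module $Q$ has Hodge--Tate weight $m$. For $0 \leq i < m$, the Lie algebra of $\Gamma$ therefore acts on $t^i Q/t^{i+1} Q$ by a non-zero scalar. Thus $H^0(L, Q/t^m Q) = 0$ for every finite $L/\Q_p$, and the map
\begin{equation}\label{eqn_tm}
H^1(L, t^m Q) \to H^1(L, Q)
\end{equation}
is injective.

The characters $\delta(\pm m)$ are totally even and non-trivial, so (\ref{eqn_assume}) and the Euler characteristic formula give $H^1(F^+, \delta(\pm m)) = 0$. Let $\xi$ lie in the kernel of (\ref{eqn_minus}). Then $\xi$ comes from a class $\xi' \in H^1(F^+, \frb \otimes \delta)$, and $\xi'$ is determined by its image
\[ h \in H^1(F^+, \delta) \subset \Hom(G_{F,S}, \Q_p). \]

Let $w | p$ be a place of $F$. By the injectivity of (\ref{eqn_tm}), $\xi'$ maps to zero in $H^1(F_w, t^m Q)$. By (\ref{eqn_factor}), $h$ then maps to zero in $H^1(F_w, \cR/t)$. This implies that the representation $\left( \begin{smallmatrix} 1 & h \\ 0 & 1 \end{smallmatrix} \right)$ of $G_{F_w}$ has Sen operator zero. By Sen's theorem \cite{Sen80}, inertia acts on it through a finite quotient, so $h$ is unramified at $w$.

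A homomorphism to $\Q_p$ is automatically unramified away from $p$. The class group of $F$ is finite, so $h = 0$. Hence $\xi = 0$.
\end{proof}

\section{Completed homology}\label{sec_completed}

\subsection{Set-up}

Let $M$ be the first completed homology, with $\Q_p$-coefficients, of the tower of modular curves for $\PGL_2$ of tame level $1$. Thus $M = H_1(\Delta, \Lambda_U)$, where $\Delta = \mathrm{PSL}_2(\Z)$ acts by right translation. The group $\Delta$ is a free product of two finite groups. The Mayer--Vietoris sequence therefore identifies $M$ with a left ideal of $\Lambda_U$.

Let $\T$ be the closed $\Z_p$-algebra of endomorphisms of $M$ generated by the operators $T_l$, $l \neq p$. We recall some standard facts (see \cite{Eme06} and \cite[\S 6.1]{Pan22}).
\begin{itemize}
\item The ring $\T$ is a finite product of complete Noetherian local $\Z_p$-algebras with finite residue fields. It carries a continuous two-dimensional pseudocharacter of $G_{\Q, \{p\}}$, of determinant $\epsilon^{-1}$, which sends $\Frob_l$ to $T_l$.
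\item For even $k \geq 4$ there is a Hecke-equivariant isomorphism
\begin{equation}\label{eqn_es}
\Hom_{\Lambda_U}(M, L_k) \cong H^1(\Delta, L_k).
\end{equation}
Over $\Qbar_p$, the right-hand side is the sum of a two-dimensional eigenspace for each eigenform of weight $k$ and a one-dimensional Eisenstein eigenspace.
\item Each eigenform $f$ thus determines a homomorphism $\T \to \Qbar_p$, under which the pseudocharacter becomes $\tr r_f$. We write $\frp_f$ for its kernel.
\end{itemize}

\begin{proposition}\label{prop_fibre}
Let $\frp$ be a maximal ideal of $\T[1/p]$ at which the pseudocharacter is absolutely irreducible. Then $M/\frp M$ is a pseudo-null $\Lambda$-module.
\end{proposition}
\begin{proof}
The dual of $M/\frp M$ is a Hecke eigenspace in the completed cohomology of modular curves. By \cite[Proposition 6.1.5]{Pan22}, its locally analytic vectors have an infinitesimal character, determined by the Sen weights at $\frp$. By \cite[Theorem 1.5]{DPS23}, an admissible Banach representation with this property has Gelfand--Kirillov dimension strictly less than twice the dimension of the flag variety. Here that means at most $1$.
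\end{proof}

\subsection{Closed sets of eigenforms}

For a set $\cB$ of eigenforms, let $I_\cB = \cap_{f \in \cB} \frp_f$. We call $\cB$ \emph{closed} if it contains every eigenform $f$ such that $\frp_f \supset I_\cB$. Finite unions of closed sets are closed.

\begin{lemma}\label{lem_closed}
Let $K$ be a number field, let $\chi : G_{K,S} \to \{\pm 1\}$ be a character, and let $j \geq 1$. Then the set $\cB$ of eigenforms $f$ with $H^2(K, W_j(f) \otimes \chi) \neq 0$ is closed.
\end{lemma}
\begin{proof}
Suppose that $\frp_{f_0} \supset I_\cB$. Choose a prime $\frq \subset \frp_{f_0}$ which is minimal over $I_\cB$, and let $A = \T/\frq$. The primes $\frp_f \supset \frq$ with $f \in \cB$ are dense in $\Spec A$.

In the notation of \S \ref{sec_pseudo}, choose $g_0, h_0$ with $\sigma = \mathsf b(g_0) \mathsf c(h_0) \notin \frp_{f_0}$, and normalize so that $\mathsf b(g_0) = 1$. The entries $\mathsf c(h)$ then generate an ideal $\mathfrak{c} \subset A$ which contains $\sigma$. The finite $A$-module $P = A \oplus \mathfrak{c}$ is Galois stable, the action on it is continuous, and $P[1/\sigma]$ is free of rank $2$. Let
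\[ H = H^2(K, \Sym^{2j} P \otimes \epsilon^j \chi). \]
This is a finite $A$-module \cite[Proposition 4.2.3]{Nek06}.

The functor $H^2(K, -)$ is right exact. So if $f$ is an eigenform with $\frp_f \supset \frq$ and $\sigma \notin \frp_f$, then the fibre of $H$ at $f$ is $H^2(K, W_j(f) \otimes \chi)$. The support of $H$ is therefore dense, hence all of $\Spec A$. Taking the fibre at $f_0$ gives $f_0 \in \cB$.
\end{proof}

\begin{proposition}\label{prop_proportion}
Let $\cB$ be a closed set which omits some eigenform. Then there is $c > 0$ such that $\cB$ omits at least $ck$ eigenforms of each sufficiently large even weight $k$.
\end{proposition}
\begin{proof}
There is $\tau \in I_\cB$ which is non-zero at the omitted form. Choose $y \in M$ with $u = \tau y \neq 0$, and regard $M$ as a left ideal of $\Lambda_U$.

Each $v \in L_k$ defines an element $\phi_v \in \Hom_{\Lambda_U}(M, L_k)$, given by $x \mapsto xv$. We have $(\phi_v \circ \tau)(y) = uv$. The rank of $\tau$ on the space (\ref{eqn_es}) is therefore at least $\dim u L_k$. On the other hand, it is at most $2n_k + 1$, where $n_k$ is the number of eigenforms of weight $k$ outside $\cB$. Now apply Lemma \ref{lem_rank}.
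\end{proof}

\begin{theorem}\label{thm_curve}
Let $I \subset \T$ be an ideal such that $\dim (\T/I)[1/p] \leq 1$. Then the number of eigenforms $f$ of weight $k$ with $\frp_f \supset I$ is bounded independently of $k$.
\end{theorem}
\begin{proof}
We may assume that $I$ is a prime ideal not containing $p$. Let $B = (\T/I)[1/p]$. If $B$ is a field, then it is finite over $\Q_p$, and the result is clear. So assume that $\dim B = 1$.

Let $N_0$ be the $\Lambda$-torsion submodule of $M/IM$, and let $N$ be the quotient. Both carry commuting actions of $\Lambda_U$ and $B$. There is an exact sequence
\[ 0 \to \Hom_{\Lambda_U}(N, L_k) \to H^1(\Delta, L_k)[I] \to \Hom_{\Lambda}(N_0, L_k). \]
The last term has bounded dimension, by Theorem \ref{thm_fu}. It is therefore enough to show that no eigenform occurs in the first term.

Suppose that $f$ occurs there. Then $N/\frp_f N \neq 0$. The reducible locus of the pseudocharacter is closed in $\Spec B$ and does not contain $\frp_f$, so it is a finite set of closed points. Choose a non-zero element $\tau \in \frp_f B$ which vanishes at none of them.

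The ring $B/\tau B$ is Artinian. Hence $N/\tau N$ has a finite filtration, each of whose graded pieces is a quotient of $M/\frp M$ for some maximal ideal $\frp$ of $B/\tau B$. By Proposition \ref{prop_fibre}, $N/\tau N$ is pseudo-null. By Lemma \ref{lem_bijective} it is zero, which contradicts $N/\frp_f N \neq 0$.
\end{proof}

\subsection{Regular primes}

If $\overline{r}_f$ is reducible, then its constituents are characters unramified outside $p$, with product $\omega^{-1}$. So $\overline{r}_f^{\mathrm{ss}} = \omega^{a-1} \oplus \omega^{-a}$ for some $a$. In this case we say that $f$ is \emph{of class $a$}.

\begin{proposition}\label{prop_regular}
Suppose that $p$ is regular. Let $\cB$ be a closed set which omits some eigenform $f_0$ of class $a$. Then the number of eigenforms in $\cB$ of class $a$ and weight $k$ is bounded independently of $k$.
\end{proposition}
\begin{proof}
Since $p$ is regular and $\Q(\zeta_p)$ has a single $p$-adic place, $H^2(G_{\Q(\zeta_p), \{p\}}, \F_p)$ vanishes. Therefore $H^2(G_{\Q,\{p\}}, \omega^i) = 0$ for all $i$, and $H^1(G_{\Q,\{p\}}, \omega^{2a-1})$ is one-dimensional.

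Let $\overline{r}$ be the non-split extension of $\omega^{-a}$ by $\omega^{a-1}$. Its endomorphisms are scalar, and $H^2(G_{\Q,\{p\}}, \ad^0 \overline{r}) = 0$. Its universal deformation ring with determinant $\epsilon^{-1}$ is therefore $R \cong \Z_p \llbracket x, y \rrbracket$.

We claim that $R$ is topologically generated by traces. It is enough to show that a deformation to $\F_p[\varepsilon]$ with constant trace is trivial. Choose a basis which diagonalizes $c$. The diagonal entries are then constant, so $\mathsf b(g) \mathsf c(h) = 0$ for all $g, h$. Some $\mathsf b(g)$ is a unit, so $\mathsf c = 0$. The deformation is thus an extension of $\omega^{-a}$ by $\omega^{a-1}$, whose class generates the free rank one module $H^1(G_{\Q,\{p\}}, \omega^{2a-1}) \otimes \F_p[\varepsilon]$. Such an extension is isomorphic to the trivial deformation. This proves the claim.

By Ribet's lemma \cite[Proposition 2.1]{Rib76}, if $f$ is of class $a$ then $r_f$ has a lattice which deforms $\overline{r}$. This gives a map $R \to \cO_f$, where $\cO_f$ is the ring of integers in a finite extension of $\Q_p$. For any set $\Sigma$ of forms of class $a$, the rings $R$ and $\T$ have the same image in $\prod_{f \in \Sigma} \cO_f$, namely the closed subring generated by the traces. So $\T/I_\Sigma$ is a quotient of $R$.

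Let $\Sigma$ be the set of forms of class $a$ in $\cB$. The surjection $\T/I_{\Sigma \cup \{f_0\}} \to \T/I_\Sigma$ is not injective, because $\cB$ is closed and omits $f_0$. Hence $\T/I_\Sigma$ is a proper quotient of $\Z_p \llbracket x, y \rrbracket$, and $\dim (\T/I_\Sigma)[1/p] \leq 1$. Now apply Theorem \ref{thm_curve}.
\end{proof}

\section{The non-abelian Leopoldt conjecture}\label{sec_proofs}

\subsection{Unobstructed forms}

Theorems \ref{thm_cm} and \ref{thm_converse} both follow from the next statement.

\begin{theorem}\label{thm_general}
Let $K$ be a number field, let $\chi : G_{K,S} \to \{\pm 1\}$ be a character with $H^2(K, \chi) = 0$, and let $J \geq 1$. Let $\cB$ be the set of eigenforms $f$ such that $H^2(K, W_j(f) \otimes \chi) \neq 0$ for some $1 \leq j \leq J$.
\begin{enumerate}
\item If $p \in \{3,5,7\}$, then $\cB$ contains a bounded number of forms of each weight.
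\item If $p$ is regular, then $\cB$ contains a bounded number of residually reducible forms of each weight.
\item There is $c > 0$ such that $\cB$ omits at least $ck$ forms of each sufficiently large even weight $k$.
\end{enumerate}
\end{theorem}
\begin{proof}
The set $\cB$ is closed by Lemma \ref{lem_closed}. By Proposition \ref{prop_one_form}, it omits a form of each of the finitely many classes. The third assertion therefore follows from Proposition \ref{prop_proportion}, and the second from Proposition \ref{prop_regular}.

The primes $3$, $5$ and $7$ are regular. Every mod $p$ eigensystem of level one is a twist of one occurring in weight at most $p+1$ \cite[Theorem 3.4]{Edi92}, and there are no cusp forms of weight less than $12$. For these three primes every eigenform is therefore residually reducible, and the first assertion follows from the second.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_cm} and \ref{thm_converse}]
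Let $e_1, \dots, e_n$ be the exponents of $G$, and let $J$ be the largest. Kostant's decomposition of $\frg$ under the principal homomorphism gives
\[ \frg_f = W_{e_1}(f) \oplus \dots \oplus W_{e_n}(f). \]
If Leopoldt's conjecture holds for $(K, p)$, then $H^2(K, \Q_p) = 0$. Theorem \ref{thm_converse} is then the case $\chi = 1$ of Theorem \ref{thm_general}.

Now let $F$ be a CM field, and suppose that the Weyl group contains $-1$. Then every $e_i$ is odd. By Shapiro's lemma and Proposition \ref{prop_real}, we have for every eigenform $f$
\[ H^2(F, \frg_f) = H^2(F^+, \frg_f) \oplus H^2(F^+, \frg_f \otimes \delta) = \bigoplus_{i=1}^n H^2(F^+, W_{e_i}(f) \otimes \delta). \]
By Lemma \ref{lem_delta}, we can apply Theorem \ref{thm_general} with $K = F^+$ and $\chi = \delta$. This proves Theorem \ref{thm_cm}.
\end{proof}

\begin{remark}
The condition on the Weyl group is used only through Proposition \ref{prop_real}. For even $j$ the group $H^1_f(F^+, W_j(f)(1))$ is non-zero, and at the Eisenstein point one meets $H^2(F^+, \Q_p)$. Neither half of the argument applies to that summand unless Leopoldt's conjecture is known for $F^+$.
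\end{remark}

\subsection{The regulator}\label{sec_regulator}

Let $F$ be a CM field of degree $2d$. In the notation of \S \ref{sec_eisenstein}, let $z = (f, \alpha) \in Z$ be a point of weight $k'$ with $s_z \neq 0$, defined over a finite extension $E/\Q_p$. We now write $W = \ad^0 \rho_f$ and $Q = Q_z$. The tangent space to the functor of trianguline deformations of fixed determinant is
\[ H^1_\alpha(F, W) = \ker \Big( q : H^1(F, W) \to \bigoplus_{w | p} H^1(F_w, Q) \Big). \]

The triangulation gives $D(W)$ a filtration with graded pieces $Q^\vee$, $\cR$ and $Q$, where the inclusion $Q^\vee \subset D(W)$ is the transpose of $q$. The module $Q$ is crystalline of Hodge--Tate weight $k'-1$. Its Frobenius eigenvalue has valuation $k' - 1 - 2m > 0$.

Let $L/\Q_p$ be finite. Then $H^0(L, Q) = 0$, and by purity no graded piece of $D(W(1))$ has invariants over $L$. For a crystalline module $D$ we have
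\[ h^1_f(L, D) = h^0(L, D) + \dim D_{\mathrm{dR}}(D|_L)/\mathrm{Fil}^0 \]
(see \cite[\S 2]{Nak14}). Together with duality and the Euler characteristic formula, this shows the following.
\begin{itemize}
\item We have $h^1(L, Q) = [L : \Q_p]$ and $H^1_f(L, Q) = 0$.
\item The group $H^1(L, Q^\vee(1))$ equals $H^1_f(L, Q^\vee(1))$, and embeds in $H^1_f(L, W(1))$.
\end{itemize}
By purity, the Bloch--Kato exponential identifies $D_{\mathrm{dR}}/\mathrm{Fil}^0$ with $H^1_f$ for $D(W(1))$ and for each of its graded pieces. The piece $Q(1)$ contributes nothing, so
\[ H^1_f(L, W(1))/H^1(L, Q^\vee(1)) \cong H^1_f(L, E(1)) = \cO_L^\times \,\widehat{\otimes}\, E. \]
We define $\reg_\alpha$ to be localization at the places $w | p$ of $F$, followed by these quotient maps.

\begin{proof}[Proof of Theorem \ref{thm_regulator}]
By Proposition \ref{prop_injective}, after excluding finitely many $k$, and then finitely many points of $X$, we may assume that $z \in Z$, that $s_z \neq 0$, and that (\ref{eqn_minus}) is injective at $z$.

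The source of (\ref{eqn_minus}) has dimension $d + h^2(F^+, W \otimes \delta)$, and the target has dimension $d$. So this map is bijective, and $H^2(F^+, W \otimes \delta) = 0$. With Proposition \ref{prop_real}, we get $H^2(F, W) = 0$ and $h^1(F, W) = 3d$.

We next show that the map $H^1(F^+, W) \to \oplus_{v|p} H^1(F^+_v, Q)$ is surjective. Suppose that $\eta \in \oplus_{v|p} H^1(F^+_v, Q^\vee(1))$ annihilates its image. By Poitou--Tate duality, there is a class in $H^1(F^+, W(1))$ which localizes to $\eta$ above $p$, and to zero at the other places above $S$. This class lies in $H^1_f(F^+, W(1))$, which is zero by Proposition \ref{prop_real}. Hence $\eta = 0$.

Adding the two eigenspaces for $c$, we find that
\begin{equation}\label{eqn_surjective}
H^1(F, W) \to \bigoplus_{w | p} H^1(F_w, Q)
\end{equation}
is surjective. Its kernel $H^1_\alpha(F, W)$ has dimension $3d - 2d = d$. This is the second assertion.

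Since $H^1_f(F_w, Q) = 0$, the group $H^1_f(F^+, W \otimes \delta)$ lies in the kernel of (\ref{eqn_minus}), and so is zero. Thus $H^1_f(F, W) = 0$, and the Greenberg--Wiles formula gives $h^1_f(F, W(1)) = 3d - 2d = d$.

Finally, let $\zeta \in H^1_f(F, W(1))$ satisfy $\reg_\alpha(\zeta) = 0$. For $w | p$ we have $\zeta_w \in H^1(F_w, Q^\vee(1))$. For $w \nmid p$ we have $\zeta_w = 0$, as $H^1_f(F_w, W(1))$ vanishes by purity. By global reciprocity, $(\zeta_w)_{w | p}$ annihilates the image of (\ref{eqn_surjective}), and is therefore zero. So $\zeta$ is everywhere locally trivial. The group of such classes is dual to a subspace of $H^2(F, W) = 0$. Hence $\zeta = 0$, and $\reg_\alpha$ is injective.
\end{proof}

\end{document}
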